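\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vc}{\mathsf{vc}}
\newcommand{\alt}{\mathsf{alt}}

\title[Weak amenability of small cancellation groups]{Weak amenability of infinitely presented small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finitely generated group $G$ with a possibly infinite $C'(1/6)$ presentation, Arzhantseva and Osajda proved the Haagerup property by means of Wise's walls. If the presentation is finite, these walls give a finite dimensional cube complex and $G$ is known to be weakly amenable.

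We prove that $G$ is always weakly amenable, with Cowling--Haagerup constant $1$. This follows from a criterion for groups acting on spaces with walls, in which the dimension of the dual cube complex is replaced by the Vapnik--Chervonenkis dimension of the walls. As a consequence the group von Neumann algebra $\cL(G)$ is strongly solid in the $C'(1/33)$ case. In the $C'(1/6)$ case it has no Cartan subalgebra if $G$ is torsion-free and not cyclic.
\end{abstract}

\maketitle

\section{Introduction}

Small cancellation theory is one of the oldest ways to construct finitely generated groups with prescribed behaviour \cite{LS}. A finite $C'(1/6)$ presentation defines a hyperbolic group, while infinite ones define uncountably many groups that are not hyperbolic. This paper is about the approximation properties of these groups and the Cartan subalgebras of their von Neumann algebras.

A discrete group $G$ is \emph{weakly amenable} if the constant function $1$ is a pointwise limit of finitely supported functions with uniformly bounded Herz--Schur norms. The infimum of such bounds is the Cowling--Haagerup constant $\Lambda(G)$. Hyperbolic groups are weakly amenable by Ozawa \cite{Oz08}. Guentner--Higson \cite{GH} and Mizuta \cite{Miz} proved that $\Lambda(G)=1$ if $G$ acts properly on a finite dimensional CAT(0) cube complex. By Wise \cite{Wise} this covers the finitely presented $C'(1/6)$ groups. The required dimension is unbounded already within that class \cite{Jan}.

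For infinite presentations several related properties are known. Arzhantseva and Dru\c{t}u \cite{AD} proved rapid decay under the $C'(1/10)$ condition and deduced the metric approximation property of $C_r^\ast(G)$. Under the $C'(1/6)$ condition Arzhantseva and Osajda \cite{AO} proved the Haagerup property, and Sledd \cite{Sledd} proved that the Assouad--Nagata dimension is at most $2$. Oyakawa \cite{Oya} proved bi-exactness under the $C'(1/33)$ condition. To our knowledge weak amenability has remained open under each of these conditions. It cannot follow from a formal limit argument: Osajda's \emph{graphical} small cancellation groups \cite{Osa} are limits of hyperbolic groups, and some of them act properly on CAT(0) cube complexes without being exact. Our first aim is to settle the problem.

\vspace{0.3cm}

\noindent {\bf Theorem A.} Let $G$ be a group with a $C'(1/6)$ presentation on finitely many generators and any number of relators. Then $\Lambda(G)=1$. Equivalently, $C_r^\ast(G)$ has the completely contractive approximation property (CCAP) and $\cL(G)$ has the weak-$\ast$ CCAP.

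\vspace{0.3cm}

We derive this from a general statement on spaces with walls. A proper action on such a space is not enough for weak amenability. Counterexamples are $(\mathbb{Z}/2\mathbb{Z})\wr\mathbb{F}_2$ \cite{CSV}, \cite{Oz12} and Thompson's group $F$ \cite{Fuj}. The additional quantity that we use is the largest number $\vc(n)$ of walls that can be shattered by a set of diameter at most $n$, see Definition \ref{Dfn=VC}.

\vspace{0.3cm}

\noindent {\bf Theorem B.} Let $G$ act properly on a space with walls $V$. Then $\Lambda(G)=1$ in each of the following cases:
\begin{enumerate}
\item the function $\vc$ is bounded;
\item $\vc(n)=o(n)$ and $V$ has finite Assouad--Nagata dimension.
\end{enumerate}

\vspace{0.3cm}

Shattered walls cross pairwise, so (1) contains the theorem of Guentner--Higson and Mizuta. The difference is visible in a cycle of length $2m$. Its $m$ antipodal walls span an $m$-dimensional cube, but no three of them are shattered by the cycle itself. For Theorem A we use (2), after proving that $\vc(n)=O(\sqrt n)$ for Wise's walls.

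The proof of Theorem B builds on Caspers' proof of the weak-$\ast$ CCAP for right-angled Hecke von Neumann algebras \cite[Section 4]{Cas}, which in turn draws on Haagerup \cite{Haa} and Ozawa \cite{Oz08}. There the word length projections are bounded by combining an inclusion--exclusion formula over cliques with a polynomial count of the prefixes of a word. For us a clique is a set of pairwise crossing walls. At distance $n$ it can have size comparable to $n$, so that the full formula has exponential cost. We replace the count of prefixes by a count of the sets of walls that two paths can have in common. This count allows us to truncate the formula at degree $o(n)$. The resulting bound is subexponential, which is enough. The truncation uses the Sauer--Shelah lemma \cite{Sau} and the $\varepsilon$-net argument, cf.\ \cite{HW}. In case (1) we also use the prediction rule of Haussler, Littlestone and Warmuth \cite{HLW}.

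\vspace{0.3cm}

Our second aim concerns Cartan subalgebras. Weak amenability is a hypothesis in the rigidity theorems of Ozawa--Popa \cite{OP}, Chifan--Sinclair \cite{CS} and Popa--Vaes \cite{PV1}, \cite{PV2}. Following \cite{PV1} we call $G$ \emph{Cartan-rigid} if for every free ergodic probability measure preserving action $G\curvearrowright\Omega$ the algebra $L^\infty(\Omega)$ is the only Cartan subalgebra of $L^\infty(\Omega)\rtimes G$ up to unitary conjugacy. Together with Oyakawa's theorem we get the following.

\vspace{0.3cm}

\noindent {\bf Corollary C.} Let $G$ be a non-amenable group with a $C'(1/33)$ presentation on finitely many generators. Then $\cL(G)$ is strongly solid and $G$ is Cartan-rigid.

\vspace{0.3cm}

Under the $C'(1/6)$ condition we use the cocycle of the walls in place of bi-exactness.

\vspace{0.3cm}

\noindent {\bf Theorem D.} Let $G$ be as in Theorem A, torsion-free and not cyclic. Then $\cL(G)$ has no Cartan subalgebra and $G$ is Cartan-rigid.

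\vspace{0.3cm}

\noindent {\it Structure.} Section \ref{Sect=Prelim} fixes notation and lists the results on small cancellation groups that we quote. In Section \ref{Sect=Shatter} we bound the number of shattered walls. Section \ref{Sect=CCAP} proves Theorem B, independently of Section \ref{Sect=Shatter}, and then Theorem A. Corollary C and Theorem D are proved in Section \ref{Sect=Cartan}.

\vspace{0.3cm}

\noindent {\it Convention.} We write $\one[\,\cdot\,]$ for the indicator of a statement, $|P|$ for the number of edges of a path or cycle $P$, and $\Phi(n,k)=\sum_{j\le k}\binom nj$. Recall that $\Phi(n,k)\le (en/k)^k$ for $1\le k\le n$.

\section{Notation and preliminaries}\label{Sect=Prelim}

\subsection{Schur multipliers}
The Schur norm $\Vert K\Vert_S$ of a kernel $K:V\times V\to\mathbb{C}$ is the infimum of $\sup_x\Vert\xi_x\Vert\sup_y\Vert\eta_y\Vert$ over all Hilbert space factorizations $K(x,y)=\langle\xi_x,\eta_y\rangle$. It is submultiplicative for the pointwise product, and it is the supremum of the norms of the restrictions to finite subsets. The norm of a block diagonal kernel is the supremum of the norms of its blocks. The Herz--Schur norm of a function $\varphi$ on a group is the Schur norm of $(g,h)\mapsto\varphi(g^{-1}h)$. For these facts and for the equivalences in Theorem A see \cite[Section 12.3 and Appendix D]{BO}.

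\subsection{Spaces with walls}
A \emph{space with walls} is a set $V$ with an indexed family of partitions into two sides, called walls, such that the set $W(x,y)$ of walls separating $x$ from $y$ is always finite. We give $V$ the pseudo-metric $D(x,y)=|W(x,y)|$. An action of $G$ on $V$ that permutes the walls is \emph{proper} if for $o\in V$ and each $n$ the set $\{g \mid D(o,go)\le n\}$ is finite.

\begin{dfn}\label{Dfn=VC}
A set $Y\subseteq V$ \emph{shatters} a finite set of walls $\cS$ if for every choice of one side of each wall in $\cS$ some point of $Y$ lies in all the chosen sides. We let $\vc(n)$ be the largest cardinality of a set of walls that is shattered by a set of diameter at most $n$.
\end{dfn}

We say that $V$ has \emph{finite Assouad--Nagata dimension} if there are $N$ and $C$ with the following property. For every $n\ge1$ the space $V$ is covered by $N$ families of sets of diameter at most $Cn$, such that distinct sets of one family are at distance greater than $n$.

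For a finite set $I$, the Vapnik--Chervonenkis (VC) dimension of $\cF\subseteq\{0,1\}^I$ is the largest size of a set $J\subseteq I$ with $\cF|_J=\{0,1\}^J$. We identify subsets of $I$ with their indicators.

\begin{thm}[\cite{Sau}, \cite{HLW}]\label{Thm=VC}
Let $\cF\subseteq\{0,1\}^I$ have VC dimension at most $k$.
\begin{enumerate}
\item $|\cF|\le\Phi(|I|,k)$.
\item Join two elements of $\cF$ if they differ in exactly one coordinate. This graph has an orientation in which every out-degree is at most $k$.
\end{enumerate}
\end{thm}

\subsection{Small cancellation groups}\label{Sect=SC}
Let $G=\langle S\mid\cR\rangle$, where $S$ is finite and $\cR$ is a set of non-empty cyclically reduced words that is closed under inverses and cyclic permutations. The presentation is $C'(\lambda)$ if every common prefix of two distinct words $r,r'\in\cR$ has length less than $\lambda|r|$. We assume that it is $C'(1/6)$.

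Let $X$ be the Cayley graph with each edge subdivided into $8$ edges, and let $d$ be its path metric. A \emph{cell} is the subgraph traced by a closed path whose label is a relator. A path is \emph{reduced} if it does not backtrack. We use two classical facts.

\begin{enumerate}
\item[(G1)] Every cell $R$ is an embedded cycle, so $|R|$ is even and at least $8$. If $R'\ne R$ is another cell, then $R\cap R'$ is empty or a path of length less than $|R|/6$, possibly a single vertex. See \cite[Sections 2 and 3]{Wise}.
\item[(G2)] (Greendlinger's lemma, \cite[Theorem V.4.5]{LS}.) An embedded cycle that is not a cell contains $j\ge2$ edge-disjoint subpaths $P_i$, each an arc of a cell $H_i$, with $|P_i|>\theta_j|H_i|$. Here $\theta_2=5/6$, $\theta_3=2/3$ and $\theta_j=1/2$ for $j\ge4$.
\end{enumerate}

A \emph{wall} $\omega$ of $X$ is a class of edges for the equivalence relation generated by being opposite in a cell. It \emph{crosses} the cells that contain one of its edges. Its \emph{carrier} $N(\omega)$ is the union of $\omega$ and the cells that it crosses. The first two of the following statements are due to Wise \cite[Section 3]{Wise}, and the third is the main result of \cite{AO}.

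\begin{enumerate}
\item[(W1)] A cell crossed by $\omega$ contains exactly two edges of $\omega$. The bipartite incidence graph $T_\omega$ between the edges of $\omega$ and the cells crossed by $\omega$ is a tree.
\item[(W2)] Deleting the edges of $\omega$ leaves exactly two components, and each edge of $\omega$ joins them. The carrier is convex: it contains every geodesic between two of its vertices.
\item[(W3)] The vertex set of $X$ is in this way a space with walls, and $D$ is bi-Lipschitz equivalent to $d$.
\end{enumerate}

\section{Shattering walls}\label{Sect=Shatter}

We keep the notation of Section \ref{Sect=SC}. We show that a set of diameter $n$ shatters $O(\sqrt n)$ walls. First we prove that a fixed proportion of a shattered set crosses a single cell. Then we study the patterns that occur on the walls of one cell.

\subsection{Carriers}
The description of carriers in this subsection goes back to Wise \cite{Wise}. We prove it in the form that we need.

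\begin{lem}\label{Lem=Gallery}
Two cells crossed by $\omega$ that share no edge of $\omega$ are disjoint.
\end{lem}
\begin{proof}
Take a counterexample $R_0,R_m$ for which the path $R_0,e_1,R_1,\ldots,e_m,R_m$ in $T_\omega$ is as short as possible. Then $m\ge2$. For $0<i<m$ the arcs $R_{i-1}\cap R_i$ and $R_i\cap R_{i+1}$ contain opposite edges of $R_i$. By (G1) their distance along $R_i$ exceeds $|R_i|/6$. By minimality two of the cells meet only if their indices are consecutive modulo $m+1$. It follows that no vertex lies in three of them.

Let $c=p_0\cdots p_m$ be a shortest closed path with $p_i\subseteq R_i$. Each $p_i$ is non-trivial. Consecutive ones meet only at their junction, since otherwise $c$ could be shortened. So $c$ is an embedded cycle. For $0<i<m$ we have $|p_i|>|R_i|/6$, so $R_i$ is the only cell containing $p_i$. The junction of $p_m$ and $p_0$ is not in $R_1$. Hence $c$ is not a cell.

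Let $P\subseteq c$ be an arc of a cell $H$ with $|P|>|H|/2$. Suppose that $H=R_i$. Then $P$ contains no junctions other than endpoints of $p_i$, and by (G1) it does not lie in a single $p_j$ with $j\ne i$. So $P\cup p_i$ is an arc of $R_i$, and replacing it by the complementary arc shortens $c$. This is impossible, so $H$ differs from all $R_i$. By (G1) the arc $P$ then has edges in at least four of the $p_i$. Hence it contains two consecutive ones, which can only be $p_m$ and $p_0$. Thus no two such arcs are edge-disjoint, contradicting (G2).
\end{proof}

For $e\in\omega$ let $Z(e)$ be the union of $e$ and all intersections of two distinct cells containing $e$. By (G1) it is a union of arcs issuing from the midpoint of $e$, any two of which meet in a common initial segment. So it is a tree.

Let $R$ be a cell with edges $e,e'\in\omega$. Then $R\cap Z(e)$ is an arc that extends beyond $e$ by less than $|R|/6-1$ on either side, and likewise for $e'$. The two remaining arcs of $R$ have length greater than $|R|/6$, and we call them \emph{free}. By Lemma \ref{Lem=Gallery} no other cell crossed by $\omega$ meets the interior of a free arc, and a crossed cell that meets $Z(e)$ contains $e$. So $N(\omega)$ consists of the disjoint trees $Z(e)$, joined by free arcs whose interior vertices have degree $2$ in $N(\omega)$.

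We say that a path starting at $z\in Z(e)$ \emph{points away from $e$} if its first edge is neither $e$ nor on the arc of $Z(e)$ from $z$ to $e$. The above description gives the following.

\begin{enumerate}
\item[$(\ast)$] A reduced path in $N(\omega)$ that points away from $e$ stays in one cell $R\supseteq e$, and uses no edge of $\omega$, until it ends or has traversed a whole free arc of $R$.
\end{enumerate}

\begin{lem}\label{Lem=Third}
If $N(\omega)$ contains an arc $P$ of a cell $H$ with $|P|\ge|H|/3$, then $\omega$ crosses $H$.
\end{lem}
\begin{proof}
Suppose not. Then $P$ contains no edge of $\omega$, and by (G1) it contains no whole free arc. If $P$ misses all $Z(e)$, it lies in one crossed cell. Otherwise split $P$ at the vertex of $P\cap Z(e)$ that is nearest to $e$ in $Z(e)$. Both parts point away from $e$, so by $(\ast)$ each lies in a crossed cell. Now (G1) gives $|P|<|H|/3$.
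\end{proof}

\subsection{Reduction to one cell}

\begin{lem}\label{Lem=Gap}
Let $N_1,N_2$ be intersecting carriers. Let $\sigma$ be a geodesic from $a$ to $b\ne a$ with $\sigma\cap N_1=\{a\}$ and $\sigma\cap N_2=\{b\}$. Then $\sigma$ lies in a cell.
\end{lem}
\begin{proof}
Choose a vertex $v\in N_1\cap N_2$ minimizing $d(a,v)+d(v,b)$. By convexity there are geodesics $[a,v]\subseteq N_1$ and $[v,b]\subseteq N_2$. They meet only in $v$, so together with $\sigma$ they form an embedded cycle. Suppose that it is not a cell, and take arcs $P_i\subseteq H_i$, $1\le i\le j$, as in (G2). These are not geodesic, so each has one of the corners $a,v,b$ in its interior. Hence $j\le3$ and $|P_i|>2|H_i|/3$.

Suppose that $v$ is the only interior corner of $P_i$. One of the two parts of $P_i$ has length greater than $|H_i|/3$, say the part in $[a,v]$. Then $H_i\subseteq N_1$ by Lemma \ref{Lem=Third}. So the endpoint $q$ of $P_i$ on $[v,b]$ lies in $N_1\cap N_2$. Going around the other side of $H_i$ shows that $d(a,q)+d(q,b)<d(a,v)+d(v,b)$, a contradiction.

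This excludes $j=3$. So $j=2$, and one of the arcs, say $P_1$, has a single interior corner, say $a$. We have $|P_1|>5|H_1|/6$, while its part in $\sigma$ has length at most $|H_1|/2$. So its part in $[a,v]$ has length greater than $|H_1|/3$, and again $H_1\subseteq N_1$. But then the first edge of $\sigma$ lies in $N_1$, which is a contradiction.
\end{proof}

\begin{lem}\label{Lem=TwoCells}
Let $\gamma$ be a geodesic starting at $v$. Consider the walls $\omega$ that have an edge in $\gamma$ and satisfy $v\in N(\omega)$. There are at most two cells, each meeting $\gamma$, such that all but at most one of these walls cross one of the cells.
\end{lem}
\begin{proof}
Let $\gamma_\omega$ be the initial segment of $\gamma$ that ends with its first edge $e$ in $\omega$. By convexity $\gamma_\omega\subseteq N(\omega)$. Call a subpath of $\gamma$ \emph{heavy} if it is an arc of a cell $H$ of length at least $|H|/3$. If there are heavy subpaths, choose one, $P\subseteq H$, that ends first. Every $\gamma_\omega$ that contains a heavy subpath contains $P$, and then $\omega$ crosses $H$ by Lemma \ref{Lem=Third}.

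Suppose that $\gamma_\omega$ has no heavy subpath, and apply $(\ast)$ to $\gamma_\omega$ read backwards from $e$. If it traversed a free arc of a cell $R$, then together with $e$ it would cover an arc of $R$ of length greater than $|R|/2-|R|/6$, which is heavy. So $\gamma_\omega$ is a single edge or lies in a cell. The longest of these segments contains all the others. So either there is at most one such wall, or they all cross one cell.
\end{proof}

\begin{lem}\label{Lem=OneCell}
Let a set $Y$ of $d$-diameter at most $n$ shatter a set of walls $\cS$ with $|\cS|>4$. Then there is a cell $R$ that is crossed by at least $(|\cS|-4)/9$ walls of $\cS$ and satisfies $d(y,R)\le2n$ for all $y\in Y$.
\end{lem}
\begin{proof}
The carriers of any two walls $\omega,\omega'\in\cS$ intersect. Otherwise the connected graph $N(\omega)$ lies on one side of $\omega'$. The other side is connected and contains no edge of $\omega$. So it lies on one side of $\omega$, and $\{\omega,\omega'\}$ is not shattered.

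Take two points of $Y$ that are separated by all walls of $\cS$, and join them by a geodesic $\sigma$. For $\omega\in\cS$ the set $I_\omega=\sigma\cap N(\omega)$ is a subpath of $\sigma$ containing an edge of $\omega$. Let $a$ be the earliest terminal point of these subpaths and let $b$ be their latest initial point. If $b$ does not come after $a$, then every $I_\omega$ contains $a$. Otherwise the part of $\sigma$ between $a$ and $b$ lies in a cell $H$, by Lemma \ref{Lem=Gap}. Then every $I_\omega$ contains $a$, contains $b$, or lies between them. In the last case $\omega$ crosses $H$.

Apply Lemma \ref{Lem=TwoCells} to the four subpaths of $\sigma$ that lead from $a$ or $b$ to an endpoint of $\sigma$. We find that all but four walls of $\cS$ cross one of at most nine cells, each of which meets $\sigma$. As $|\sigma|\le n$ the lemma follows.
\end{proof}

\subsection{Patterns on a cell}
Let $R$ be an oriented cell and let $y$ be a vertex of $X$. Give an edge of $R$ the sign $+$ if its terminal vertex and $y$ lie on the same side of its wall, and the sign $-$ otherwise. Opposite edges get opposite signs. So the vertices of $R$ at which the sign changes come in antipodal pairs. Let $\alt(y,R)$ be the number of these pairs. It does not depend on the orientation, and it equals $1$ if $y\in R$.

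\begin{lem}\label{Lem=Alt}
We have $\alt(y,R)\le3+3\sqrt{d(y,R)}$.
\end{lem}
\begin{proof}
We use induction on $\ell=d(y,R)$, for all cells at once. Let $z\in R$ be a vertex nearest to $y$ and let $\gamma$ be a geodesic from $z$ to $y$. The signs for $y$ and for $z$ agree on every edge whose wall has no edge in $\gamma$. If this covers all edges of $R$, then $\alt(y,R)=1$.

Otherwise let $\omega$ be any wall that crosses $R$ and has an edge in $\gamma$. Up to that edge $\gamma$ lies in $N(\omega)$. The first edge of $\gamma$ is not in $R$, so $z$ is not interior to a free arc. Hence $z\in Z(e)$ for an edge $e\in\omega$ of $R$, and $\gamma$ points away from $e$. Since $\gamma$ reaches an edge of $\omega$, property $(\ast)$ gives a cell $R'\ne R$ that contains $e$ and an initial segment of $\gamma$ of length greater than $|R'|/6$. By (G1) only one cell contains such an initial segment. So $R'$ does not depend on $\omega$.

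Put $J=R\cap R'$ and $j=|J|$. Then $1\le j<|R'|/6$, so $d(y,R')\le\ell-j$. We have shown that the signs for $y$ and $z$ agree outside $J$ and its opposite arc. On $J$ the signs for $y$ are the same in $R$ and in $R'$, for compatible orientations. We count one pair of sign changes for $z$, two for the endpoints of $J$, and those in the interior of $J$. This gives
\[
\alt(y,R)\le3+\min\{j,\alt(y,R')\}\le3+\min\{j,\,3+3\sqrt{\ell-j}\}.
\]
If $j\le3\sqrt\ell$ we are done. If $j>3\sqrt\ell$, then $\sqrt{\ell-j}\le\sqrt\ell-j/(2\sqrt\ell)\le\sqrt\ell-3/2$, and we are done as well.
\end{proof}

\begin{prop}\label{Prop=Shatter}
A set of vertices of $X$ of $d$-diameter at most $n$ shatters at most $40+27\sqrt{2n}$ walls.
\end{prop}
\begin{proof}
Let $Y$, $\cS$ and $R$ be as in Lemma \ref{Lem=OneCell}, and suppose that $k$ walls of $\cS$ cross $R$. Each has exactly one edge in a fixed half of $R$. Since these walls are shattered, there is $y\in Y$ for which the signs of these $k$ edges alternate. Then $k-1\le\alt(y,R)\le3+3\sqrt{2n}$, and $|\cS|\le9k+4$.
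\end{proof}

\section{Completely contractive approximation property}\label{Sect=CCAP}

Let $V$ be any space with walls and put $\chi_n(x,y)=\one[D(x,y)=n]$. We show that under the assumptions of Theorem B the norms $\Vert\chi_n\Vert_S$ grow subexponentially. We do this first on sets of diameter comparable to $n$ and then on all of $V$.

\subsection{Truncated inclusion--exclusion}

\begin{lem}\label{Lem=Expansion}
Let $n,h\ge1$ be integers. Let $A$ be a set with $|A|\le n$ and let $\cF$ be a family of subsets of $A$ with $|\cF|^2<e^{h^2/n}$. For every $f:\cF\to\mathbb{C}$ with $|f|\le1$ there are coefficients $c(E)$ such that
\[
f(B)=\sum_{E\subseteq B,\ |E|\le2h}c(E)\quad\text{for all }B\in\cF,\qquad \sum_E|c(E)|\le16^h\,\Phi(n,h).
\]
\end{lem}
\begin{proof}
We may assume that $A\ne\emptyset$. Pick $h$ points of $A$ independently and uniformly. They all miss a given set of more than $h$ elements with probability at most $e^{-h^2/n}$. By a union bound there is $M\subseteq A$ with $|M|\le h$ such that for $B,B'\in\cF$,
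\begin{equation}\label{Eqn=Net}
B\cap M=B'\cap M\quad\Longrightarrow\quad|B\triangle B'|\le h.
\end{equation}
For each $T\in\{B\cap M\mid B\in\cF\}$ choose $B_T\in\cF$ with $B_T\cap M=T$. Extend $f$ by zero to all subsets of $A$ and set
\[
c_T(E)=\sum_{F\subseteq E}(-1)^{|E\setminus F|}f(B_T\triangle F),\qquad E\subseteq A.
\]
Then $|c_T(E)|\le2^{|E|}$, and M\"obius inversion gives $f(B)=\sum_{E\subseteq B\triangle B_T}c_T(E)$. By \eqref{Eqn=Net} we obtain for $B\in\cF$,
\[
f(B)=\sum_T\sum_{|E|\le h}c_T(E)\,\one[B\cap M=T]\,\one[E\subseteq B\triangle B_T].
\]
This sum has at most $2^h\Phi(n,h)$ terms, with coefficients bounded by $2^h$. In each term the two indicators form a product of at most $2h$ factors $\one[a\in B]$ or $1-\one[a\in B]$. Expanding it gives at most $4^h$ terms $\pm\one[E'\subseteq B]$ with $|E'|\le2h$. Collecting terms proves the lemma.
\end{proof}

Let $\beta(n)$ be the supremum of $\Vert\chi_m|_{Y\times Y}\Vert_S$ over all $m$ and all $Y\subseteq V$ of diameter at most $n$.

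\begin{prop}\label{Prop=Local}
If $\vc(n)=o(n)$, then $\beta(n)\le e^{o(n)}$.
\end{prop}
\begin{proof}
Fix $0<\varepsilon<1/4$ and put $h=\lceil\varepsilon n\rceil$. As $\log\Phi(n,\vc(n))=o(n)$, we have $\Phi(n,\vc(n))^2<e^{h^2/n}$ for all large $n$. For such $n$ let $Y$ have diameter at most $n$, and fix $m$ and $o\in Y$. For $x\in Y$ put
\[
A_x=W(o,x),\qquad\cF_x=\{A_x\cap A_y\mid y\in Y\}.
\]
Then $|A_x|\le n$ and $D(x,y)=|A_x|+|A_y|-2|A_x\cap A_y|$. The family $\cF_x$ has VC dimension at most $\vc(n)$. By Theorem \ref{Thm=VC} (1) it satisfies the assumption of Lemma \ref{Lem=Expansion}.

For $0\le j\le n$ apply that lemma to the function $B\mapsto\one[\,|A_x|+j-2|B|=m\,]$ on $\cF_x$. Call the coefficients $c_{x,j}(E)$, and put $c_{x,j}(E)=0$ if $E\not\subseteq A_x$. Then for $x,y\in Y$,
\[
\chi_m(x,y)=\sum_{j=0}^n\sum_{|E|\le2h}c_{x,j}(E)\cdot\one[\,|A_y|=j,\ E\subseteq A_y\,].
\]
This is an inner product of two vectors indexed by the pairs $(j,E)$. The first depends only on $x$ and has norm at most $(n+1)16^h\Phi(n,h)$. The second depends only on $y$ and has norm at most $\Phi(n,2h)^{1/2}$. Therefore
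\[
\limsup_{n}\frac{\log\beta(n)}{n}\le\varepsilon\log16+\varepsilon\log\frac e\varepsilon+\varepsilon\log\frac e{2\varepsilon},
\]
and the right hand side tends to $0$ with $\varepsilon$.
\end{proof}

\subsection{Length projections}

\begin{prop}\label{Prop=CutDown}
In both cases of Theorem B there is a constant $C$ with $\Vert\chi_n\Vert_S\le C\beta(Cn)$ for all $n\ge1$. In particular $\Vert\chi_n\Vert_S\le e^{o(n)}$.
\end{prop}
\begin{proof}
\emph{Case (2).} Take the $N$ families from the definition of finite Assouad--Nagata dimension at scale $2n$, and replace each set by its $n$-neighbourhood. We get a cover by sets $U$ of diameter at most $Cn$, with $C$ independent of $n$, such that each point lies in at most $N$ of them. For each $x$ choose a member $U(x)$ that contains the ball of radius $n$ around $x$. On each $U$ write $\chi_n(x,y)=\langle\xi^U_x,\eta^U_y\rangle$ with $\Vert\xi^U_x\Vert\le2\beta(Cn)$ and $\Vert\eta_y^U\Vert\le1$. In the direct sum of these Hilbert spaces we have
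\[
\chi_n(x,y)=\Big\langle\xi_x^{U(x)},\ \sum_{U\ni y}\eta^U_y\Big\rangle,\qquad x,y\in V.
\]
So $\Vert\chi_n\Vert_S\le2\sqrt N\beta(Cn)$.

\vspace{0.3cm}

\noindent\emph{Case (1).} Let $k\ge1$ be a bound for $\vc$. It suffices to estimate the restriction $\chi$ of $\chi_n$ to a finite set $Y$. Let $I$ be the finite set of walls that separate two points of $Y$. After identifying points at distance $0$, we may view $Y$ as a subset of $\{0,1\}^I$ of VC dimension at most $k$, with $D$ the Hamming distance. For every $J\subseteq I$ orient the graph on $Y|_J$ as in Theorem \ref{Thm=VC} (2).

Following \cite{HLW} we extend each $z\in Y|_J$ to a point $\widehat z\in\{0,1\}^I$. Let $i\notin J$. If $z$ has one extension in $Y|_{J\cup\{i\}}$, then $\widehat z(i)$ is its value at $i$. If it has two, they form an oriented edge, and $\widehat z(i)$ is the value of its head at $i$. So for $x\in Y$, if $\widehat{x|_J}$ and $x$ differ at $i$, then $x|_{J\cup\{i\}}$ has an outgoing edge in direction $i$.

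Now let $J$ be random, containing each $i\in I$ independently with probability $1/(n+1)$. Then $\bP(J)=n\,\bP(J\cup\{i\})$ for $i\notin J$. Hence the expected distance from $x$ to $\widehat{x|_J}$ is at most
\[
n\sum_{J'\subseteq I}\bP(J')\operatorname{outdeg}(x|_{J'})\le nk.
\]
Let $E_x$ be the event that this distance exceeds $100nk$, so that $\bP(E_x)\le1/100$. Put
\[
K_0(x,y)=\bP(x|_J=y|_J\text{ and not }E_x),\qquad K_1(x,y)=\bP(x|_J=y|_J\text{ and }E_x).
\]
We have $(K_0+K_1)(x,y)=(n/(n+1))^{D(x,y)}$, and therefore
\begin{equation}\label{Eqn=Split}
e^{-1}\Vert\chi\Vert_S\le\Vert\chi K_0\Vert_S+\Vert\chi\Vert_S\Vert K_1\Vert_S.
\end{equation}
Let $\eta_y$ be the unit vector $\sum_J\bP(J)^{1/2}\delta_{(J,y|_J)}$, and let $\xi_x$ be the part of $\eta_x$ with $J\in E_x$. Then $K_1(x,y)=\langle\xi_x,\eta_y\rangle$, so $\Vert K_1\Vert_S\le1/10$.

The kernel $\chi K_0$ is an average over $J$ of block diagonal kernels, with one block for each $z\in Y|_J$. After deleting zero rows and columns, this block is a submatrix of $\chi$ on points within distance $100nk+n$ of $\widehat z$. So $\Vert\chi K_0\Vert_S\le\beta(202nk)$. Since $\Vert\chi\Vert_S$ is finite, \eqref{Eqn=Split} gives $\Vert\chi\Vert_S\le4\beta(202nk)$.

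The last assertion follows from Proposition \ref{Prop=Local}.
\end{proof}

\begin{proof}[Proof of Theorem B]
We conclude as in \cite{Haa}. Fix $o\in V$ and put $\psi(g)=D(o,go)$. Since $D(x,y)=\Vert\one_{W(o,x)}-\one_{W(o,y)}\Vert_2^2$, the function $r^\psi$ is positive definite for $0<r<1$, and so has Herz--Schur norm $1$. The function $\varphi_{r,N}=r^\psi\one[\psi\le N]$ is finitely supported by properness. Its Herz--Schur norm is at most
\[
1+\sum_{n>N}r^n\Vert\chi_n\Vert_S.
\]
The series converges for every $r<1$ by Proposition \ref{Prop=CutDown}. Let $r\nearrow1$ and let $N=N_r$ tend to infinity fast enough. Then $\varphi_{r,N_r}\to1$ pointwise and the norms tend to $1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $V=G$, viewed as a set of vertices of $X$, with the walls of $X$. By (W3) the metric $D$ is bi-Lipschitz equivalent to the word metric. So the action is proper, and Proposition \ref{Prop=Shatter} gives $\vc(n)=O(\sqrt n)$. By \cite{Sledd} the word metric of a finitely generated $C'(1/6)$ group has Assouad--Nagata dimension at most $2$. Hence Theorem B (2) applies.
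\end{proof}

\section{Absence of Cartan subalgebras}\label{Sect=Cartan}

A finite von Neumann algebra is \emph{strongly solid} if the normalizer of each diffuse amenable subalgebra generates an amenable algebra. A representation $\pi$ of $G$ on $\cH$ is \emph{non-amenable} if $\mathcal{B}(\cH)$ has no state that is invariant under conjugation by $\pi(G)$. We quote the following results.

\begin{thm}\label{Thm=Rigid}
Let $G$ be a countable non-amenable group with $\Lambda(G)=1$.
\begin{enumerate}
\item {\rm (\cite{CS}, \cite{PV2})} If $G$ is bi-exact, for instance hyperbolic, then $\cL(G)$ is strongly solid and $G$ is Cartan-rigid.
\item {\rm (\cite{OP}, \cite{PV1})} If $G$ has a proper $1$-cocycle into a non-amenable representation, then $\cL(G)$ has no Cartan subalgebra and $G$ is Cartan-rigid.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Corollary C]
Finitely generated $C'(1/33)$ groups are bi-exact \cite{Oya}. Apply Theorem A and Theorem \ref{Thm=Rigid} (1).
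\end{proof}

We return to the notation of Section \ref{Sect=SC}. Let $\Sigma$ be the set of sides of walls of $X$.

\begin{lem}\label{Lem=NoMean}
If $G$ is torsion-free and $\cR$ is infinite, then $\Sigma$ has no $G$-invariant mean.
\end{lem}
\begin{proof}
There are finitely many orbits of edges in $X$, hence finitely many orbits in $\Sigma$. So an invariant mean would give one on $K\backslash G$, where $K$ is the stabilizer of a side of some wall $\omega$. Edges and cells have finite, hence trivial, stabilizers. So $K$ acts freely on the tree $T_\omega$ and is a free group.

Let $Q$ be the presentation complex of $G$, with one $2$-cell for each relator up to inversion and cyclic permutation. No relator is a proper power, because cells are embedded and $G$ is torsion-free. Such a $C'(1/6)$ presentation complex is aspherical \cite{CCH}. So the cover $Q_K$ with fundamental group $K$ has $H_2(Q_K)=0$. As $Q_K$ is $2$-dimensional, its boundary map on $2$-chains is injective. Hence a finite subcomplex of $Q_K$ has no more $2$-cells than edges.

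Fix $k=2|S|+1$ different $2$-cells of $Q$, and let $B\subseteq G$ be the finite set of elements represented by prefixes of their boundary words. The invariant mean gives a non-empty F{\o}lner set $F\subseteq K\backslash G$ with $|FB|\le2|F|$. Lift the $k$ cells to $Q_K$ at every vertex of $F$. This gives $k|F|$ different $2$-cells. All their vertices lie in $FB$, so their union has at most $2|S||F|<k|F|$ edges. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem D]
By Theorem A we have $\Lambda(G)=1$. If $\cR$ is finite, then $G$ is hyperbolic. It is non-elementary, as it is torsion-free and not cyclic. So Theorem \ref{Thm=Rigid} (1) applies, and a non-amenable strongly solid factor has no Cartan subalgebra.

Let $\cR$ be infinite. A conjugation invariant state on $\mathcal{B}(\ell^2(\Sigma))$ restricts to an invariant mean on $\ell^\infty(\Sigma)$. So the representation on $\ell^2(\Sigma)$ is non-amenable by Lemma \ref{Lem=NoMean}, and in particular $G$ is non-amenable. Let $\Sigma_g$ be the set of sides that contain $g$. Then $b(g)=\one_{\Sigma_g}-\one_{\Sigma_1}$ is a $1$-cocycle with $\Vert b(g)\Vert^2=2D(1,g)$. It is proper by (W3), and Theorem \ref{Thm=Rigid} (2) finishes the proof.
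\end{proof}

\begin{rmk}
We do not know whether $\cL(G)$ is strongly solid for every group $G$ as in Theorem A. By Theorem \ref{Thm=Rigid} (1) it would now suffice to extend Oyakawa's bi-exactness theorem to the $C'(1/6)$ condition.
\end{rmk}

\end{document}
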